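\documentclass[reqno,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\oM}{\overline{M}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

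\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{An asymptotic formula for the solubility of a resultant equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(B)$ count the integer quadratic polynomials of height at most $B$ that have resultant $\pm1$ with some integer polynomial of odd degree. Browning and Chan showed that $N(B)\ll B^3/\sqrt{\log B}$. We prove that $N(B)\sim cB^3/\sqrt{\log B}$ for an explicit $c>0$. We also obtain an asymptotic formula for the sum of the odd parts of the class numbers of quadratic fields. The main step extends Smith's theorem on $2$-primary class groups to non-maximal orders, counted with a divisor weight.
\end{abstract}

\subjclass[2020]{11R29 (11E16, 11N36, 11R11, 11R45)}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

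\section{Introduction}

This paper is about how often a quadratic polynomial in $\ZZ[x]$ has unit resultant with a polynomial of odd degree. The relevant counting function is
$$
N(B)=\#\left\{(a,b,c)\in \ZZ^3:
\begin{array}{l}
|a|,|b|,|c|\leq B,\ \Res(R,ax^2+bx+c)=\pm 1\\
\text{for some $R\in \ZZ[x]$ of odd degree}
\end{array}
\right\}.
$$
Browning and Chan \cite[Thm.~1.1]{BC} proved that $N(B)\ll B^3/\sqrt{\log B}$. We know of no later improvement, and of no matching lower bound. Our main result is an unconditional asymptotic formula.

\begin{theorem}\label{t:1}
As $B\to\infty$, we have
$$
N(B)\sim \frac{2\sqrt2}{3\pi^{5/2}}\Big((31-6\log 2)\,\fS_-+3(41+6\log 2)\,\fS_+\Big)\frac{B^3}{\sqrt{\log B}},
$$
where $\fS_\pm>0$ are the local densities in \eqref{eq:S}.
\end{theorem}

The two terms come from negative and positive discriminants, respectively. A \emph{discriminant} is a non-square integer $D\equiv0,1\bmod 4$, and $\chi_D$ is its Kronecker symbol. Let $C(D)$ be the narrow class group of the order of discriminant $D$, written additively. Let $h_{2^\infty}(D)$ be the order of its Sylow $2$-subgroup, and let $G(D)$ be the Sylow $2$-subgroup of $2C(D)$. By genus theory,
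\begin{equation}\label{eq:genus}
h_{2^\infty}(D)=2^{\mu(D)-1}|G(D)|,\qquad \mu(D)=\sum_p\mu_p(D).
\end{equation}
Here $\mu_p(D)=\mathbf 1_{p\mid D}$ for odd $p$, while $\mu_2(D)$ is $0$ if $D$ is odd or $D\equiv 4\bmod{16}$, is $2$ if $32\mid D$, and is $1$ otherwise.

Let $D\in\ZZ_p$ be non-zero, with $D\equiv0,1\bmod 4$ if $p=2$. Write $\cO_p$ for the quadratic $\ZZ_p$-algebra of discriminant $D$, and $K_p=\cO_p\otimes\QQ_p$. Let $H_p$ be the torsion subgroup of $K_p^\times/\QQ_p^\times\cO_p^\times$, and let $A_p(D)$ be the Sylow $2$-subgroup of $2H_p$. This finite group is trivial when $\cO_p$ is maximal. For odd $p$ it is trivial unless $D=p^{2e}D'$ with $e\geq1$ and $p\nmid D'$, and then it is the $2$-part of a cyclic group of order $\frac12(p-(\frac{D'}{p}))$. On the set of such $D$ we use the measure
$$
d\fm_p=\Big(1-\frac1p\Big)^{-1/2}\,2^{-\mu_p(D)}\Big(1-\frac{\chi_D(p)}{p}\Big)^{-1}dD,
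$$
where $dD$ is the Haar probability measure of $\ZZ_p$. It has mass $1+O(p^{-2})$. Thus $\fm=\prod_p\fm_p$ is a finite measure, and $A(D)=\prod_pA_p(D)$ is finite for $\fm$-almost all $D$. We put
\begin{equation}\label{eq:S}
\fS_-=\int\frac{d\fm}{|A(D)|},\qquad
\fS_+=\int\frac{1}{|A(D)|^2}\sum_{g\in A(D)}\ord(g)\,d\fm.
\end{equation}

Let $h_{\mathrm{odd}}(K)$ be the odd part of the class number of a quadratic field $K$. In \cite{BC} its sum over $|D_K|<X$ is shown to be $O(X^{3/2}/\sqrt{\log X})$, and Gerth's heuristics \cite{Gerth} are noted to predict that this is sharp. We confirm the prediction in Section~\ref{s:disc}.

\begin{corollary}\label{c:odd}
As $X\to\infty$, we have
$$
\sum_{\substack{K/\QQ\text{ quadratic}\\ |D_K|<X}}h_{\mathrm{odd}}(K)\sim
\frac{1}{3\pi^{3/2}}\prod_p\Big(1-\frac1p\Big)^{-1/2}\Big(\frac{p}{p+1}+\frac{p-1}{2p^2}\Big)\cdot\frac{X^{3/2}}{\sqrt{\log X}}.
$$
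\end{corollary}

The main term comes from imaginary fields. Real fields contribute $O(X^{3/2}/(\log X)^{3/2})$ by \cite[\S1]{BC}, a bound that Diao \cite{Diao} has since sharpened.

By work of Landesman \cite{Land}, the function $N(B)$ essentially counts binary quadratic forms whose class has odd order. Thus we need the average of $1/h_{2^\infty}(D)$. Smith \cite{Sm17,Sm} has determined the distribution of $2$-primary class groups of quadratic fields, but there are two obstacles to quoting his theorem. The factor $2^{-\mu(D)}$ concentrates our average on a set of discriminants of density zero. Moreover, non-maximal orders contribute a positive proportion of $N(B)$, and for $D>0$ their class groups depend on the fundamental unit modulo the conductor.

We therefore prove a more general statement. Fix $f\geq1$, a finite set $\Sigma$ of primes containing the divisors of $2f$, and a class in $\QQ_v^\times/\QQ_v^{\times2}$ for each $v\in\Sigma\cup\{\infty\}$. The associated \emph{family} $\cD$ consists of all $D=D_Kf^2$ with $D_K$ a fundamental discriminant in these classes. On $\cD$ the group
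$$
A=A(D)\cong\ZZ/2^{e_1}\ZZ\oplus\dots\oplus\ZZ/2^{e_s}\ZZ\qquad(e_i\geq1)
$$
is constant. Put $u=0$ if $\cD$ is negative and $u=1$ if it is positive. For an $(n+u)\times n$ matrix $M$ over $\ZZ_2$ with rows $M_i$, define
$$
\cok_A(M)=\ZZ_2^n/\langle 2^{e_1}M_1,\dots,2^{e_s}M_s,M_{s+1},\dots,M_{n+u}\rangle.
$$
We call the first $s$ rows \emph{marked}.

\begin{theorem}\label{t:class}
Let $\cD$ be a family and let $0<\kappa\leq1$. For every finite abelian $2$-group $H$, we have
$$
\lim_{X\to\infty}\frac{\sum_{D\in\cD,\,|D|\leq X}\kappa^{\omega(D)}\mathbf 1_{G(D)\cong H}}{\sum_{D\in\cD,\,|D|\leq X}\kappa^{\omega(D)}}
=\lim_{n\to\infty}\operatorname{Prob}\big(\cok_A(M)\cong H\big),
$$
where $M$ is Haar random. The sum of these limits over all $H$ is $1$.
\end{theorem}

When $f=\kappa=1$ this is, in essence, Smith's theorem. For the $4$-rank, divisor weights were treated by Fouvry and Kl\"uners \cite{FK}, and ray class groups of imaginary quadratic fields by Pagano and Sofos \cite{PS}. Bartel and Pagano \cite{BP} have given heuristics for the odd part of ray class groups of real quadratic fields.

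Theorem~\ref{t:class} is proved in Sections~\ref{s:cok}--\ref{s:high}. No result of \cite{Sm17,Sm} is assumed, but the central ideas are Smith's: one works in a product of sets of primes, takes differences over cubes, and ends with a bilinear sum over a multiquadratic field. We apply these ideas to a presentation matrix built from Fox derivatives, of the kind introduced by Morishita \cite{Mor}. A Fourier expansion then treats all powers of $2$ at once, with no induction on pairings.

In Section~\ref{s:height} we pass from discriminants to heights. For imaginary quadratic fields, equidistribution of large subgroups of the class group is known from work of Harcos and Michel \cite{HM}. We need all orders, though only on average, and an upper bound sieve together with ergodicity suffices. The use of ergodicity is in the spirit of Aka and Einsiedler \cite{AE}. Our argument gives no rate of convergence in Theorem~\ref{t:1}, and it does not address Landesman's conjecture on a fixed degree, recorded in \cite{BC}.

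\section{Class groups as cokernels}\label{s:cok}

Let $\cG$ and $\cG_v$ be the maximal pro-$2$ quotients of the absolute Galois groups of $\QQ$ and $\QQ_v$. Fix embeddings $\overline\QQ\to\overline\QQ_v$, which give maps $\cG_v\to\cG$. Put $p^*=(-1)^{(p-1)/2}p$ for odd $p$, and put $2^*=2$ and $(-1)^*=-1$. We choose the following generators.

For odd $p$, the group $\cG_p$ is generated by a generator $\tau_p$ of inertia and a Frobenius lift $\sigma_p$ fixing $\sqrt{p^*}$. The group $\cG_2$ is generated by a Frobenius lift $\sigma_2$ and inertia elements $\tau_{-1},\tau_2$, which we take dual to the square classes $5,-1,2$. In both cases the elements $\tau$ normally generate inertia. The group $\cG_\infty$ is generated by $\sigma_\infty$. Let $F_v$ be the free pro-$2$ group on the generators of $\cG_v$.

Let $S$ be a finite set of primes containing $2$, and let $\cG_S$ be the maximal quotient of $\cG$ unramified outside $S\cup\{\infty\}$. The $\tau_\ell$ with $\ell\in S\cup\{-1\}$ are dual to the square classes $\ell^*$, and so they generate $\cG_S$. Let $F$ be the free pro-$2$ group on these symbols. For $v\in S\cup\{\infty\}$ choose a lift of $\sigma_v$ to $F$, again called $\sigma_v$. This defines maps $F_v\to F$. The next result is a form of Koch's presentation of $\cG_S$ \cite[Ch.~11]{Koch}.

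\begin{lemma}\label{l:koch}
Let $\pi$ be a continuous homomorphism from $F$ to a finite $2$-group $\Pi$. Suppose that $F_p\to F\to\Pi$ factors through $\cG_p$ for every $p\in S$. Then $\pi$ factors through $\cG_S$.
\end{lemma}

\begin{proof}
Let $Z\subset\Pi$ be central of order $2$. By induction on $|\Pi|$, we may assume that $\pi$ modulo $Z$ factors through $\cG_S$. The obstruction to lifting it to a homomorphism $\pi':\cG\to\Pi$ lies in $\mathrm{Br}(\QQ)[2]$. It vanishes at $p\in S$ by hypothesis, and at $p\notin S$ because the map is unramified there. Hence it vanishes, by reciprocity. After twisting $\pi'$ by a quadratic character, we have $\pi'(\tau_\ell)=\pi(\tau_\ell)$ for $\ell\in S\cup\{-1\}$ and $\pi'(\tau_p)=1$ for $p\notin S$. Then $\pi'$ factors through $\cG_S$ and induces $\pi$.
\end{proof}

Let $D\in\cD$, let $K=\QQ(\sqrt D)$, and let $\chi:\cG\to\{\pm1\}$ be the character of $K$. Put $\TT=\QQ_2/\ZZ_2$ and write $\TT(\chi)$ for its twist. Consider the sequence $0\to\TT(\chi)\to\mathrm{Ind}_K^\QQ\TT\to\TT\to0$. It is exact on invariants, both locally and globally, since $\TT$ is divisible. Shapiro's lemma and class field theory now give compatible isomorphisms
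$$
H^1(\cG,\TT(\chi))=\Hom(\mathbb A_K^\times/K^\times\mathbb A_\QQ^\times,\TT),\qquad
H^1(\cG_v,\TT(\chi))=\Hom(K_v^\times/\QQ_v^\times,\TT).
$$
A quadratic character $\eta$, viewed as a cocycle with values in $\TT[2]$, corresponds to the composite of $\eta$ with the norm. The coboundaries form the divisible group $\TT\epsilon$, where $\epsilon=(1-\chi)/2$.

Let $Z_p$ be the group of cocycles on $\cG_p$ whose character is trivial on $\cO_p^\times$. It contains the unramified quadratic character. Let $Z_\infty$ be the group of all cocycles on $\cG_\infty$. Then $\Hom(C(D),\TT)$ consists of the classes of global cocycles that lie in $Z_v$ for all $v$.

\begin{lemma}\label{l:double}
The group $G(D)$ is isomorphic to the group of classes of cocycles $\cG\to\TT(\chi)$ that lie in $2Z_v$ for all $v$.
\end{lemma}

\begin{proof}
We have $G(D)\cong2\Hom(C(D),\TT)$, and the elements of the latter group satisfy the local conditions. Conversely, suppose that $\phi$ satisfies them. The obstruction to halving its class lies in $\mathrm{Br}(\QQ)[2]$ and is locally trivial. Hence $\phi=2\phi'$ for a cocycle $\phi'$. At each $p$, the cocycle $\phi'$ differs from an element of $Z_p$ by a quadratic character $\eta_p$, with $\eta_p=0$ for almost all $p$. Choose a global quadratic character $\eta$ that agrees with each $\eta_p$ on inertia. Then $\phi'-\eta$ lies in every $Z_v$.
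\end{proof}

We next express these conditions as linear equations. Evaluation on the $g_p\in\{2,3\}$ generators identifies the cocycles on $F_p$ with $\TT^{g_p}$. Let $Z_p^0$ be the maximal divisible subgroup of $Z_p$. It consists of the unramified homomorphisms if $p$ splits in $K$, and of the coboundaries otherwise. In either case $Z_p^0=\TT z_p$ for a non-zero vector $z_p\in\{0,1\}^{g_p}$, and $Z_p/Z_p^0\cong\Hom(H_p,\TT)$. Thus $2Z_p/Z_p^0\cong A_p(D)$.

By the theory of elementary divisors, there are $\ZZ_2$-linear forms $\lambda_{p,j}$ for $1\leq j<g_p$, independent modulo $2$, and integers $e_{p,j}\geq0$, such that
$$
2Z_p=\{\phi\in\TT^{g_p}:2^{e_{p,j}}\lambda_{p,j}(\phi)=0\text{ for all }j\},\qquad
\bigoplus_j\ZZ/2^{e_{p,j}}\ZZ\cong A_p(D).
$$
We choose them to depend only on $f$ and on the restriction of $\chi$ to $\cG_p$. For $p\notin\Sigma$ the condition is $\phi(\tau_p)=0$ if $p\nmid D$, and it is
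\begin{equation}\label{eq:row}
\phi(\sigma_p)-\epsilon(\sigma_p)\phi(\tau_p)=0
\end{equation}
if $p\mid D$. At infinity the condition is $\phi(\sigma_\infty)=0$ if $D>0$, and it is vacuous if $D<0$.

Let $S_D=\Sigma\cup\{p:p\mid D\}$ and $n=|S_D|$. Let $S$ be any finite set of primes containing $S_D$, and suppose that we are given $p_0\mid D$ with $p_0\notin\Sigma$. Let $\phi_\ell^\chi:F\to\ZZ_2(\chi)$ be the cocycle taking the value $1$ at $\tau_\ell$ and $0$ at the other generators. Modulo $2$ it is the additive quadratic character of $\ell^*$.

We define an $(n+u)\times n$ matrix $M$ as follows. Its columns are indexed by $\ell\in(S_D\setminus\{p_0\})\cup\{-1\}$. Its rows are indexed by the forms $\lambda_{p,j}$ with $p\in S_D\setminus\{p_0\}$, together with evaluation at $\sigma_\infty$ if $D>0$. Each entry is the value of the form at $\phi_\ell^\chi$. The rows with $e_{p,j}>0$ are the marked rows, and they all belong to primes of $\Sigma$.

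\begin{lemma}\label{l:cok}
We have $G(D)\cong\cok_A(M)$.
\end{lemma}

\begin{proof}
Since $\epsilon(\tau_{p_0})=1$, every class has a unique representative with $\phi(\tau_{p_0})=0$. Apply Lemma~\ref{l:koch} to the homomorphism $(\phi,\chi):F\to\TT\rtimes\{\pm1\}$, whose image is finite. Together with Lemma~\ref{l:double}, it identifies $G(D)$ with the group of cocycles $\phi$ on $F$ such that $\phi(\tau_{p_0})=0$ and $\phi\in2Z_v$ for all $v\in S\cup\{\infty\}$. If the condition at $p_0$ is omitted, we get the Pontryagin dual of $\cok_A(M)$. It remains to show that this condition is redundant.

Suppose that $\phi$ satisfies the other conditions and that $\phi(\sigma_{p_0})\neq0$. Multiplying by a power of $2$, we may assume that $\phi(\sigma_{p_0})=\frac12$. On $F_{p_0}$ the cocycle $\phi$ is then the unramified quadratic character. By Lemma~\ref{l:koch} it descends to $\cG_S$ and defines an idele class character $\psi$. For $v\neq p_0$ we have $\psi_v(\sqrt D)=0$, since $\psi_v$ is divisible by $2$ and $\sqrt D$ has order $2$ in $K_v^\times/\QQ_v^\times$. But $\psi_{p_0}(\sqrt D)=\frac12v_{p_0}(D)=\frac12$. This contradicts the triviality of $\psi$ on $K^\times$.
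\end{proof}

\section{Dissection into cells}\label{s:cells}

Fix $\cD$ and $\kappa$, on which implied constants may depend until the end of Section~\ref{s:high}. Put
$$
\cL=\log X,\qquad z=\exp\big((\log\cL)^3\big).
$$
Give $D$ the weight $\kappa^{\omega(D)}$. By the Selberg--Delange method, the $D\in\cD$ with $|D|\leq X$ have total weight $\asymp X\cL^{\kappa-1}$. In this section, ``almost all'' refers to this weight.

Write $D=D_0x_0x_1\cdots x_m$, where $x_0>\dots>x_m$ are the prime factors of $D$ exceeding $z$. Put
$$
S_0=\Sigma\cup\{p:p\mid D_0\},\qquad n_0=|S_0|+1,\qquad q_0=4\prod_{p\in S_0}p.
$$
Let $\mathcal Q$ be the quotient of $(\ZZ/q_0\ZZ)^\times$ by its squares, so that $|\mathcal Q|=2^{n_0}$. Partition $(z,\infty)$ into intervals $(P,(1+\cL^{-10})P]$, and let $P_i$ be the left endpoint of the interval containing $x_i$. Let $\cX_i$ be the set of primes in this interval with the same class in $\mathcal Q$ as $x_i$. The \emph{cell} of $D$ is the set of products $D_0x_0'\cdots x_m'$ with $x_i'\in\cX_i$. Put
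$$
J_1=\{i\geq1:P_i\leq\exp(\cL^{1/4})\},\qquad J_2=\{i\geq1:P_i>\exp(\cL^{1/2})\}.
$$

\begin{lemma}\label{l:cells}
For almost all $D\in\cD$ with $|D|\leq X$, the following hold.
\begin{enumerate}
\item We have $n_0\leq4\log\log\cL$, $m\leq2\log\cL$ and $|J_1|,|J_2|\geq\frac\kappa5\log\cL$.
\item The $P_i$ are distinct, $|\cX_i|\geq P_i\cL^{-20}$ for all $i$, and the cell lies in $[-X,X]$.
\item The primes $x_1,\dots,x_m$ generate $\mathcal Q$, and at least $\frac\kappa5\log\cL$ of them are $3$ modulo $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the bound \cite[Thm.~01]{HT}
\begin{equation}\label{eq:HT}
\sum_{r\leq y}g(r)\ll\frac{y}{\log y}\exp\Big(\sum_{p\leq y}\frac{g(p)}p\Big),
\end{equation}
for multiplicative $g$ with $0\leq g(p^j)\leq2$. Let $\mathcal P$ be a set of primes up to $X$ with $E=\sum_{p\in\mathcal P}1/p\to\infty$. Take $g(p^j)=\kappa t$ on $\mathcal P$ and $g(p^j)=\kappa$ elsewhere, with $t$ close to $1$. Markov's inequality shows that almost all $D$ have $(\kappa+o(1))E$ prime factors in $\mathcal P$. This proves (1) and the second half of (3). We now assume (1), so that $|D_0|=X^{o(1)}$ and $2^{n_0}=\cL^{o(1)}$. Note also that $\sum1/|D_0|\ll\log z=\cL^{o(1)}$, the sum being over all possible $D_0$.

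There are $O(\cL^{11})$ intervals below $X$. Hence $O(X\cL^{-9})$ integers up to $X$ have two prime factors in one interval. The same bound holds for the number of $D$ whose cell leaves $[-X,X]$. Given $D_0$, the primes lying in sets $\cX_i$ with $|\cX_i|<P_i\cL^{-20}$ have reciprocal sum $O(2^{n_0}\cL^{-9})$. Thus (2) fails for $O(X\cL^{-8})$ values of $D$.

Put $y=\exp(\cL^{1/2})$, so that $x_0>y$. If $x_1,\dots,x_m$ do not generate $\mathcal Q$, some non-principal quadratic character $\psi$ modulo $q_0$ equals $1$ at every prime factor of $D$ in $(z,y]$. We have
$$
\sum_{p\leq y}\frac{\psi(p)}{p}=\log L\Big(1+\frac1{\log y},\psi\Big)+O(1)\leq\log\log q_0+O(1)\ll\log\log\cL.
$$
Hence the primes in $(z,y]$ with $\psi(p)=-1$ have reciprocal sum at least $(\frac14-o(1))\log\cL$. By \eqref{eq:HT}, the weight of such $D$ with given $D_0$ and $\psi$ is at most $X|D_0|^{-1}\cL^{\kappa-1-\kappa/4+o(1)}$. Summing over $\psi$ and $D_0$ completes the proof.
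\end{proof}

Properties (1)--(3) depend only on the cell. The cells having them are disjoint subsets of $\cD$, and the weight is constant on each. It therefore suffices to prove Theorem~\ref{t:class} in each such cell, uniformly as $X\to\infty$.

We fix one of these cells and let $x=(x_0,\dots,x_m)$ be uniformly distributed on $\cX_0\times\dots\times\cX_m$. Take $S=S_0\cup\cX_0\cup\dots\cup\cX_m$, so that the group $F$ is independent of $x$. Let $\chi_x$ be the character of $D_0x_0\cdots x_m$, and let $M(x)$ be the matrix of Lemma~\ref{l:cok} with $p_0=x_0$. It has $n=n_0+m$ columns. We label the row and the column of $x_i$ by $i$, for $1\leq i\leq m$, and call them \emph{large}. The forms defining the other rows are constant on the cell, because the restriction of $\chi_x$ to $\cG_p$ is constant for $p\in S_0$. We shall use repeatedly that
\begin{equation}\label{eq:small}
n_0=o(m),\qquad \cL=z^{o(1)},\qquad 2^{n^2}=z^{o(1)}.
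\end{equation}

\section{The matrix modulo \texorpdfstring{$2$}{2}}\label{s:two}

Separating the large rows and columns, we write the reduction of $M(x)$ as
$$
\oM(x)=\begin{pmatrix}M_{11}&M_{12}\\ M_{21}&Y\end{pmatrix},
$$
with $Y$ of size $m\times m$. The other three blocks are constant on the cell. By Lemma~\ref{l:cells}(3), the columns of $M_{21}$ are independent. The same statement shows that $-1$, the primes of $S_0$ and $x_1,\dots,x_m$ generate $\prod_{v\in S_0\cup\{\infty\}}\QQ_v^\times/\QQ_v^{\times2}$. Hence the rows of $(M_{11}\ M_{12})$ are independent.

Write $[a/p]\in\FF_2$ for the additive Legendre symbol. For $i\neq j$ we have $Y_{ij}=[x_j^*/x_i]$. By \eqref{eq:row}, the entry $Y_{ii}$ is $\epsilon(\sigma_{x_i})$ modulo $2$, which differs by a constant from $\sum_{0\leq j\leq m,\,j\neq i}[x_j^*/x_i]$. Quadratic reciprocity gives $Y+Y^T=\Omega$, where $\Omega_{ij}=1$ precisely when $i\neq j$ and $x_i\equiv x_j\equiv3\bmod4$. Thus $\Omega$ is constant and $\rank\Omega\gg m$. Since $x_0$ contributes to each diagonal entry, the solutions $Y$ of $Y+Y^T=\Omega$ are in bijection with the assignments of values to the symbols $(\frac{x_i}{x_j})$, for $0\leq i<j\leq m$.

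For coefficients bounded by $1$ and supported on odd integers, we have \cite[Lemma~2]{FI}
\begin{equation}\label{eq:jacobi}
\sum_{a\leq P}\sum_{b\leq P'}\alpha_a\beta_b\Big(\frac ab\Big)\ll PP'\big(P^{-1/6}+P'^{-1/6}\big)(\log 3PP')^{7/6}.
\end{equation}
Given a non-empty product of our symbols, choose one of its factors and fix the other variables. Then \eqref{eq:jacobi} shows that the product has mean $O(z^{-1/7})$. By \eqref{eq:small}, each solution $Y$ occurs with probability $(1+o(1))2^{-m(m+1)/2}$. In the rest of this section we may therefore take $Y$ to be a uniformly random solution. Matrices of this kind are studied in \cite{GL}.

Let $y$ be an $h\times m$ matrix of rank $h$. Then
\begin{equation}\label{eq:unif}
\text{$yY$ is uniform on the $2^{hm-\binom h2}$ matrices $Z$ with $Zy^T+yZ^T=y\Omega y^T$.}
\end{equation}
This is clear when the rows of $y$ are the first $h$ unit vectors, and the general case follows on replacing $Y$ by $gYg^T$ for a suitable invertible $g$.

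For any $(n+u)\times n$ matrix $\oM$ over $\FF_2$, let $W\subset\FF_2^{n+u}$ be its left kernel. Let $V\subset\FF_2^n$ be the common kernel of its unmarked rows, so that $\dim V\leq\dim W+s$. The \emph{type} of $\oM$ is the isomorphism class of $W$ equipped with the projection $\pi:W\to\FF_2^s$ to the marked coordinates. We write row vectors as $b=(b',b'')$, where $b''$ consists of the large coordinates.

\begin{lemma}\label{l:type}
The type of $\oM(x)$ has a limiting probability distribution as $X\to\infty$. It is the same as that of a uniformly random $(n+u)\times n$ matrix as $n\to\infty$.
\end{lemma}

\begin{proof}
For a linear map $\lambda:\FF_2^h\to\FF_2^s$, let $I(h,\lambda)$ be the number of linear injections $\iota:\FF_2^h\to W$ with $\pi\iota=\lambda$. We claim that
\begin{equation}\label{eq:mom}
\EE\, I(h,\lambda)\to2^{h(u-s)}
\end{equation}
in both models. This is immediate for uniformly random matrices.

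For $\oM(x)$, let $\mathcal K=\{b:b'M_{11}+b''M_{21}=0\}$. Since the columns of $M_{21}$ are independent, $\mathcal K$ has dimension $m+u$ and $\pi$ is surjective on it. A vector $b\in\mathcal K$ lies in $W$ if and only if $b''Y=b'M_{12}$. Moreover $b\mapsto b''$ is injective on $W$, since the rows of $(M_{11}\ M_{12})$ are independent.

There are $2^{h(m+u-s)}$ tuples $b_1,\dots,b_h\in\mathcal K$ with the prescribed images under $\pi$. The $b_i''$ are independent for a proportion $1-o(1)$ of them, and only these tuples can contribute. By \eqref{eq:unif}, such a tuple lies in $W$ with probability $2^{-hm+\binom h2}$ if it is pairwise orthogonal for the alternating form
$$
\beta(b_1,b_2)=b_1'M_{12}b_2''^{\,T}+b_2'M_{12}b_1''^{\,T}+b_1''\Omega b_2''^{\,T},
$$
and with probability $0$ otherwise. On $\mathcal K\cap\ker\pi$ this form has rank at least $\rank\Omega-O(n_0)$, which tends to infinity. Hence any non-empty product of the signs $(-1)^{\beta(b_i,b_j)}$, $i<j$, has mean $o(1)$, as one sees by fixing all but two of the vectors. A proportion $2^{-\binom h2}+o(1)$ of the tuples is therefore orthogonal, and \eqref{eq:mom} follows.

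To recover the distribution, we use the identity
$$
\sum_{j\geq0}(-1)^j2^{\binom j2}\binom wj_2=\mathbf 1_{w=0}
$$
for Gaussian binomial coefficients, whose partial sums are alternately upper and lower bounds. Counting extensions of an injection gives
$$
I(h,\lambda)\binom{\dim W-h}{j}_2=\frac{1}{2^{hj}|\mathrm{GL}_j(\FF_2)|}\sum_{\lambda'}I(h+j,\lambda'),
$$
where $\lambda'$ runs over the $2^{js}$ extensions of $\lambda$. It follows that in both models
$$
\EE\big(I(h,\lambda)\mathbf 1_{\dim W=h}\big)\to2^{h(u-s)}\sum_{j\geq0}\frac{(-1)^j2^{\binom j2+j(u-h)}}{|\mathrm{GL}_j(\FF_2)|},
$$
the series being absolutely convergent. The left side is a fixed positive multiple of the probability of the type $(\FF_2^h,\lambda)$. No mass escapes, since $\EE|W|=O(1)$ by \eqref{eq:mom}.
\end{proof}

For $1\leq i\leq m$, let $v_i\in V^*$ and $w_i\in W^*$ be the $i$-th large coordinate functions. Fix $k_0\geq2$. We call $\oM$ \emph{generic} if, for each $J\in\{J_1,J_2\}$, every element of $V^*\times W^*$ equals $(v_i,w_i)$ for at least $k_0$ indices $i\in J$.

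\begin{lemma}\label{l:generic}
The matrix $\oM(x)$ is generic with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. Call $y\in\FF_2^m$ unbalanced if $|\sum_{i\in J}(-1)^{y_i}|>\delta|J|$ for $J=J_1$ or $J=J_2$. By Hoeffding's inequality there are $O(2^{(1-c)m})$ such vectors, for some $c=c(\delta)>0$. We show that the expected number of non-zero $(a,b)\in V\times W$ with $a''+b''$ unbalanced is $o(1)$.

Such a pair satisfies
$$
a''Y=a'M_{21}^T+a''\Omega,\qquad b''Y=b'M_{12}.
$$
Also $a''=0$ forces $a=0$, and $b''=0$ forces $b=0$. Fix one of the $2^{o(m)}$ choices of $(a',b')$ and apply \eqref{eq:unif}. The pairs in which exactly one of $a'',b''$ vanishes contribute $O(2^{(1-c)m}2^{-m})$. Those with $a'',b''$ distinct and non-zero contribute $O(2^{(2-c)m}2^{-2m})$. If $a''=b''\neq0$, then $a''\Omega$ is determined, and the contribution is $O(2^{m-\rank\Omega}2^{-m})$. This proves the assertion.

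Suppose that $\dim(V\times W)\leq d$, and take $\delta=2^{-d-1}$. If there is no pair as above, Fourier inversion shows that each element of $V^*\times W^*$ occurs for at least $2^{-d-1}|J|$ indices $i\in J$. By Lemma~\ref{l:type}, the probability that $\dim(V\times W)>d$ is small when $d$ is large. The lemma follows.
\end{proof}

\section{The matrix modulo higher powers of \texorpdfstring{$2$}{2}}\label{s:high}

Write $\mathrm e(t)=\exp(2\pi it)$ for $t\in\TT\subset\QQ/\ZZ$, and $\langle\xi,M\rangle=\operatorname{tr}(\xi^TM)$. Implied constants may now depend on $k_0$. The following estimate is the heart of the paper.

\begin{lemma}\label{l:key}
Let $2\leq k\leq k_0$ and let $\oM$ be a generic value of $\oM(x)$. Let $\xi$ be an $(n+u)\times n$ integer matrix whose reduction modulo $2$ is a non-zero element of $W\otimes V$. Then
$$
\EE_x\ \mathbf 1_{\oM(x)=\oM}\ \mathrm e\big(2^{-k}\langle\xi,M(x)\rangle\big)\ll z^{-c}
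$$
for some $c=c(k_0)>0$.
\end{lemma}

We first prove a bilinear estimate. Let $F^2$ be the Frattini subgroup of $F$. The Fox derivative $\partial_\ell:F\to\ZZ_2[F/F^2]$ is the cocycle, for the action by multiplication, that takes the value $1$ at $\tau_\ell$ and $0$ at the other generators. Thus $\phi_\ell^\chi=\chi\circ\partial_\ell$.

Let $T\subset J_1$ have $k-1$ elements, and choose $x_t\neq x_t'$ in $\cX_t$ for each $t\in T$. Put
$$
E=\QQ\big(\sqrt{x_tx_t'}:t\in T\big),\qquad\Gamma=\Gal(E/\QQ).
$$
Since $x_tx_t'\equiv1\bmod8$, only the primes $x_t,x_t'$ ramify in $E$. Let $\Phi_\ell:F\to\FF_2[\Gamma]$ be the image of $\partial_\ell$.

\begin{lemma}\label{l:bilinear}
Let $i\in J_2$ and $j\in J_1\setminus T$, and let $\lambda:\FF_2[\Gamma]\to\FF_2$ be a non-zero linear form. Suppose that $\alpha_p,\beta_q$ are bounded by $1$ and supported on primes that split completely in $E$. Then
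$$
\EE_{p\in\cX_i}\EE_{q\in\cX_j}\ \alpha_p\beta_q(-1)^{\lambda(\Phi_q(\sigma_p))}\ll z^{-1/3}.
$$
\end{lemma}

\begin{proof}
Sort the split primes $q\in\cX_j$ by the values $\Phi_q(\sigma_\ell)$, where $\ell$ runs over the primes $x_t,x_t'$. There are $O(1)$ classes, so we may assume that $\beta$ is supported on one of them.

Let $q\neq q'$ lie in this class and put $\Phi=\Phi_q+\Phi_{q'}$. The associated homomorphism $F\to\FF_2[\Gamma]\rtimes\Gamma$ satisfies the hypothesis of Lemma~\ref{l:koch}. Indeed, if $\ell$ ramifies in $E$ then $\Phi$ vanishes on $F_\ell$. If $\ell\in\{q,q'\}$ then $F_\ell$ maps into the elementary abelian group $\FF_2[\Gamma]$, and $F_\ell\to\cG_\ell$ is an isomorphism on Frattini quotients. At every other prime the inertia generators map to the identity.

Thus $\Phi$ is a Galois cocycle. It restricts to a $\Gamma$-equivariant homomorphism $\Gal(\overline\QQ/E)\to\FF_2[\Gamma]$, which is surjective because $\Phi(\tau_q)=1$. Hence $(-1)^{\lambda\circ\Phi}$ is a non-trivial quadratic Hecke character of $E$. It is unramified at the finite primes not dividing $qq'\prod_tx_tx_t'$, and at most tamely ramified at the rest. Both the norm of its conductor and the discriminant of $E$ are therefore $\exp(O(\cL^{1/4}))$.

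Fix $q_1$ in the class, and let $\psi_q$ be the character attached to $\Phi_q+\Phi_{q_1}$. Then $\psi_q\psi_{q'}$ is non-principal for $q\neq q'$. A split prime $p\in\cX_i$ lies below a prime $\mathfrak p$ of $E$ of norm $p$, determined by our fixed embedding, and
$$
\psi_q(\mathfrak p)=(-1)^{\lambda(\Phi_q(\sigma_p))}(-1)^{\lambda(\Phi_{q_1}(\sigma_p))}.
$$
By Cauchy--Schwarz and positivity, the square of the modulus of our average is
$$
\ll\frac1{|\cX_i|}\sum_{\mathfrak a}e^{-\mathrm N\mathfrak a/P_i}\,\big|\EE_q\,\beta_q\psi_q(\mathfrak a)\big|^2,
$$
where $\mathfrak a$ runs over the non-zero integral ideals of $E$. Expand the square. When $q=q'$, the sum over $\mathfrak a$ is $O(P_i\cL^{|\Gamma|})$, by the bound for the mean of the $|\Gamma|$-fold divisor function. When $q\neq q'$, we apply Mellin inversion and use the convexity bound for Hecke $L$-functions on the critical line. This bounds the sum by $P_i^{1/2}\exp(O(\cL^{1/4}))$. In total we get
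$$
\ll\cL^{O(1)}\Big(z^{-1}+P_i^{-1/2}\exp(O(\cL^{1/4}))\Big)\ll z^{-2/3},
$$
since $P_i>\exp(\cL^{1/2})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:key}]
View $\xi$ modulo $2$ as a non-zero bilinear form on $W^*\times V^*$. Its large entry in position $(i,j)$ is the value of this form at $(w_i,v_j)$. Choose $(w,v)$ at which the form equals $1$. Since $\oM$ is generic, there are $i\in J_2$, $j\in J_1$ and a set $T\subset J_1$ of size $k-1$ such that
$$
(v_i,w_i)=(0,w),\qquad(v_j,w_j)=(v,0),\qquad(v_t,w_t)=(0,0)\quad(t\in T).
$$
Put $U=T\cup\{i,j\}$. Then $\xi_{ij}$ is the only odd entry of $\xi$ in $U\times U$. We fix $x_l$ for $l\notin U$, and write $p=x_i$ and $q=x_j$.

The terms $\epsilon(\sigma_{x_l})\in\{0,1\}$ on the large diagonal of $M(x)$ are determined by $\oM(x)$. Deleting them changes our average by a constant factor of modulus $1$. Call the resulting matrix $M^\circ(x)$, and put $\theta(x)=2^{-k}\langle\xi,M^\circ(x)\rangle\in\TT$. Each entry of $M^\circ(x)$ is a fixed linear combination of values $\phi_\ell^{\chi_x}(\rho)$. Here $\ell$ depends only on the prime attached to the column, and $\rho\in F$ only on the place attached to the row.

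Given $x_l'\in\cX_l$ for $l\in U$, let $\Delta_l$ take the difference between the values at $x_l$ and at $x_l'$. Put $\Delta_{U'}=\prod_{l\in U'}\Delta_l$ for $U'\subset U$. Fix $\ell$ and $\rho$, and write $\partial_\ell(\rho)=\sum_gc_gg$. The character $\chi_x$ is a fixed character times $\prod_l\chi_{x_l^*}$, and so
$$
\Delta_{U'}\,\phi_\ell^{\chi_x}(\rho)=\sum_{g\in F/F^2}\pm c_g\prod_{l\in U'}\big(\chi_{x_l^*}(g)-\chi_{x_l'^*}(g)\big).
$$
Each bracket is $0$ or $\pm2$. Hence the sum is divisible by $2^{|U'|}$. If $x_t\neq x_t'$ for all $t\in T$, we also find that
$$
\Delta_T\,\phi_\ell^{\chi_x}(\rho)\equiv2^{k-1}\lambda_0(\Phi_\ell(\rho))\bmod{2^k}.
$$
Here $\lambda_0$ is the coefficient of the element of $\Gamma$ that negates every $\sqrt{x_tx_t'}$.

Now apply $\Delta_U$ to an entry of $M^\circ(x)$. If the entry is not an off-diagonal entry of $U\times U$, at least $k$ of the $k+1$ differences act only through $\chi_x$. The result is then divisible by $2^k$. For an off-diagonal entry of $U\times U$ the result is divisible by $2^{k-1}$, and the coefficient from $\xi$ is even except at $(i,j)$. Hence
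$$
\Delta_i\Delta_j\big(\Delta_T\theta-\tfrac12\lambda_0(\Phi_q(\sigma_p))\big)=0
$$
in $\TT$, for all choices of $p,q,x_i',x_j'$. It follows that, for fixed $x_t\neq x_t'$,
\begin{equation}\label{eq:split}
\mathrm e(\Delta_T\theta)=\alpha_p'\beta_q'(-1)^{\lambda_0(\Phi_q(\sigma_p))},\qquad|\alpha_p'|=|\beta_q'|=1.
\end{equation}

Applying Cauchy--Schwarz once for each $t\in T$, we obtain
$$
\Big|\EE_{(x_l)_{l\in U}}\mathbf 1_{\oM(x)=\oM}\,\mathrm e(\theta(x))\Big|^{2^{k-1}}
\leq\EE_{(x_t,x_t')_{t\in T}}\big|\EE_{p,q}\ \Xi(p,q)\,\mathrm e(\Delta_T\theta)\big|.
$$
Here $\Xi(p,q)$ indicates that the reduction of $M$ is $\oM$ at all $2^{k-1}$ vertices of the cube. The terms with $x_t=x_t'$ for some $t$ contribute $O(\cL^{20}/z)$.

For the other terms, recall that prescribing $\oM(x)$ amounts to prescribing the symbols $(\frac{x_l}{x_{l'}})$. Thus
$$
\Xi(p,q)=\alpha_p\beta_q\cdot\tfrac12\Big(1\pm\Big(\frac{q^*}p\Big)\Big),
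$$
where $\alpha,\beta$ are indicator functions. They are supported on primes at which $x_t$ and $x_t'$ have the same symbol for all $t$, and such primes split completely in $E$. Moreover $(\frac{q^*}p)=(-1)^{\lambda_1(\Phi_q(\sigma_p))}$, where $\lambda_1$ is the augmentation. Both $\lambda_0$ and $\lambda_0+\lambda_1$ are non-zero, since $|\Gamma|\geq2$. By \eqref{eq:split} and Lemma~\ref{l:bilinear}, the inner average is $O(z^{-1/3})$.
\end{proof}

We will also need some facts about the random matrix model.

\begin{lemma}\label{l:model}
For Haar random $M$, the orders $|\cok_A(M)|$ form a tight family as $n\to\infty$. The mean of $1/|\cok_A(M)|$ tends to
$$
\frac1{2|A|}\quad\text{if }u=0,\qquad\qquad\frac{3}{4|A|^2}\sum_{g\in A}\ord(g)\quad\text{if }u=1.
$$
\end{lemma}

\begin{proof}
Let $\cok(M)$ be the quotient of $\ZZ_2^n$ by all the rows. Its law tends to the Cohen--Lenstra measure, which gives $H$ the mass $\eta_u|H|^{-u}|\mathrm{Aut}\,H|^{-1}$, where $\eta_u=\prod_{i>u}(1-2^{-i})$; see \cite{Wood}. Hence the mean of $1/|\cok(M)|$ tends to $\eta_u/\eta_{u+1}=1-2^{-u-1}$.

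Sending the generators of $A$ to the marked rows gives an exact sequence
$$
\{b\in\ZZ_2^{n+u}:bM=0\}\to A\to\cok_A(M)\to\cok(M)\to0,
$$
whose first map reduces the marked coordinates. This proves tightness. If $u=0$, the first group is almost surely trivial. If $u=1$, it is almost surely generated by a primitive vector $b$. Left multiplication by $\mathrm{GL}_{n+1}(\ZZ_2)$ preserves Haar measure and $\cok(M)$. So a random generator $b$ is uniform among primitive vectors and is independent of $\cok(M)$. Its image $g\in A$ becomes uniform as $n\to\infty$, and $|\cok_A(M)|=|\cok(M)|\,|A|/\ord(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
Choose $k_0\geq2$ with $2^{k_0-1}H=0$, and put $\Psi(M)=\mathbf 1_{\cok_A(M)\cong H}$. This depends only on $M$ modulo $2^{k_0}$. It is invariant under $M\mapsto g_1Mg_2$ whenever $g_1,g_2$ are invertible over $\ZZ_2$ and the marked columns of $g_1$ are those of the identity.

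Let $\Psi_0(\oM)$ be the mean of $\Psi$ over the lifts of $\oM$. Modulo $2$, the matrices $g_1$ give all automorphisms of $\FF_2^{n+u}$ that preserve $\pi$. They therefore act transitively on the subspaces $W$ of a given type. The matrices $g_2$ act transitively on the $\oM$ with a given left kernel. So for fixed $n$, the value $\Psi_0(\oM)$ depends only on the type. It is also independent of $n$. Indeed, adjoining an identity block in new unmarked rows and new columns preserves the type, and eliminating this block from a uniform lift leaves a uniform lift of the original matrix.

Expand $\Psi$ in a Fourier series on the lifts of $\oM$ modulo $2^{k_0}$. The constant term is $\Psi_0(\oM)$. Every other term is a multiple of $\mathrm e(2^{-k}\langle\xi,M\rangle)$, with $2\leq k\leq k_0$ and with $\xi$ non-zero modulo $2$. Consider the substitutions
$$
M\mapsto M+2^{k-1}MZ,\qquad M\mapsto M+2^{k-1}Z'M,
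$$
where $Z,Z'$ are integer matrices and the marked columns of $Z'$ vanish. They permute the lifts and preserve $\Psi$. They multiply the exponential by $(-1)^{\langle\xi,\oM Z\rangle}$ and $(-1)^{\langle\xi,Z'\oM\rangle}$, respectively. So the Fourier coefficient vanishes unless all these signs are $1$. This means that, modulo $2$, the columns of $\xi$ lie in $W$ and its rows lie in $V$.

For generic $\oM$, Lemma~\ref{l:key} therefore applies to every non-constant term that occurs. There are $2^{O(n^2)}=z^{o(1)}$ choices of $\oM$ and of the term. By Lemma~\ref{l:generic}, we conclude that
$$
\EE_x\Psi(M(x))=\EE_x\Psi_0(\oM(x))+o(1).
$$
By Lemma~\ref{l:type}, the right side converges to the limit of the Haar mean of $\Psi$. Lemmas~\ref{l:cok} and~\ref{l:cells} now give the stated formula, and the limits sum to $1$ by Lemma~\ref{l:model}.
\end{proof}

\section{Ordering by discriminant}\label{s:disc}

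We now insert the factor $L(1,\chi_D)$ from the class number formula. Put $L_y(D)=\prod_{p\leq y}(1-\chi_D(p)/p)^{-1}$, and retain the notation $\cL=\log X$.

\begin{lemma}\label{l:L}
For $y\geq2$, we have
$$
\limsup_{X\to\infty}\frac{\sqrt\cL}{X}\sum_{\substack{|D|\leq X\\ D\text{ fundamental}}}2^{-\omega(D)}\big|L(1,\chi_D)-L_y(D)\big|\ll y^{-1/4}.
$$
\end{lemma}

\begin{proof}
Put $y_1=\cL^{30}$. The difference is $\Sigma_1+\Sigma_2+O_y(y_1^{-1/2})$. Here $\Sigma_1$ is the sum of $\chi_D(r)/r$ over the $r\leq y_1$ having a prime factor greater than $y$, and $\Sigma_2$ is the sum over all $r>y_1$.

We have $\sum_D|\Sigma_2|\ll X/\cL$. For $r>X$ this follows from the P\'olya--Vinogradov inequality. For $r\leq X$ it follows from \eqref{eq:jacobi}, after removing the powers of $2$ from $D$ and $r$ and splitting $r$ into dyadic ranges.

For $\Sigma_1$ we use the second moment. For a non-principal character $\psi$ of modulus at most a fixed power of $\cL$, we have
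$$
\sum_{\substack{d\leq X\\ d\text{ squarefree}}}\psi(d)2^{-\omega(d)}\ll_CX\cL^{-C}
$$
for every $C>0$, by \cite[Lemma~1]{FI}. On expanding the square, the pairs $r_1,r_2$ with non-square product are therefore negligible. Hence
$$
\sum_D2^{-\omega(D)}|\Sigma_1|^2\ll\frac X{\sqrt\cL}\sum_{r>y}\frac{\tau(r^2)}{r^2}+\frac X\cL\ll\frac{X}{\sqrt{y\cL}}+\frac X\cL,
$$
and Cauchy--Schwarz completes the proof.
\end{proof}

For $D=D_Kf^2$ we have $L(1,\chi_D)\leq L(1,\chi_{D_K})f/\varphi(f)$ and $\mu(D)\geq\omega(D_K)-1$. Taking $y=2$ in Lemma~\ref{l:L} and summing over $f$, we deduce that
\begin{equation}\label{eq:tail}
\sum_{\substack{|D|\leq X\\ f\geq f_0}}2^{-\mu(D)}L(1,\chi_D)\ll\frac{X}{f_0\sqrt\cL}+X^{4/5}
\end{equation}
for any $f_0\geq1$.

\begin{lemma}\label{l:mean}
Put $\gamma_-=\fS_-/\sqrt\pi$ and $\gamma_+=3\fS_+/(2\sqrt\pi)$. Then, summing over discriminants,
$$
\sum_{0<\pm D\leq X}\frac{L(1,\chi_D)}{h_{2^\infty}(D)}\sim\gamma_\pm\frac{X}{\sqrt{\log X}}.
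$$
The same holds for fundamental discriminants, provided that the integrals \eqref{eq:S} are restricted to the set where every $\cO_p$ is maximal.
\end{lemma}

\begin{proof}
By \eqref{eq:genus} and \eqref{eq:tail}, it suffices to treat a fixed conductor $f$. Let $y\geq2f$, and split the discriminants of conductor $f$ into families $\cD$ with $\Sigma=\{p\leq y\}$. On each family $L_y(D)$, $A(D)$ and $\mu(D)-\omega(D)$ are constant. The Selberg--Delange method gives
$$
\sum_{\substack{D\in\cD\\|D|\leq X}}2^{-\mu(D)}\sim\frac{X}{\sqrt{\pi\cL}}\prod_p\Big(1-\frac1p\Big)^{-1/2}\int_{\cD_p}2^{-\mu_p(D)}\,dD,
$$
where $\cD_p$ is the closure of $\cD$ in $\ZZ_p$. Let $\alpha$ be the limit in Lemma~\ref{l:model}. By Theorem~\ref{t:class} with $\kappa=\frac12$, the weighted mean of $1/|G(D)|$ on $\cD$ tends to $\alpha$. For $p>y$, the Euler factor above and $\fm_p(\cD_p)$ are both $1+O(p^{-2})$. Hence
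$$
\sum_{\substack{D\in\cD\\|D|\leq X}}\frac{L_y(D)}{h_{2^\infty}(D)}=\big(1+O(y^{-1})+o(1)\big)\,2\alpha\,\fm\Big(\prod_p\cD_p\Big)\frac{X}{\sqrt{\pi\cL}}.
$$
Sum over the families, apply Lemma~\ref{l:L}, and let $y\to\infty$.
\end{proof}

Corollary~\ref{c:odd} now follows by partial summation. Indeed, for fundamental $D<-4$ we have $h_{\mathrm{odd}}=\sqrt{|D|}L(1,\chi_D)/(\pi h_{2^\infty}(D))$. On the set where every $\cO_p$ is maximal the group $A(D)$ is trivial, and the $\fm$-measure of this set is half the Euler product in the corollary.

\section{Ordering by height}\label{s:height}

Identify $(a,b,c)$ with the form $Q=ax^2+bxy+cy^2$. Let $\cF$ be the set of primitive integral forms of non-square discriminant $D$, positive definite if $D<0$, whose class in $C(D)$ has odd order.

\subsection{The large sieve}

The first bound below is essentially the one used in \cite{BC}. We need two variants as well.

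\begin{lemma}\label{l:sieve}
The following bounds hold, with absolute implied constants, for boxes with sides parallel to the axes.
\begin{enumerate}
\item A box with sides $B_1,B_2,B_3\geq2$ contains $O(B_1B_2B_3/\sqrt{\log\min B_i})$ elements of $\cF$.
\item A cube of side $B\geq2r^2$ contains $O(B^3/(r^2\varphi(r)\sqrt{\log B}))$ elements of $\cF$ in any given class modulo $r$.
\item A cube of side $B\geq2$ contains $O(B^3/(\log B)^{3/4})$ elements of $\cF\cap(-\cF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Forms in $\cF$ lie in the principal genus. For odd $p$ they therefore avoid the classes modulo $p$ with $p\mid b^2-4ac$ and $(\frac ap)=-1$. These classes have density $\omega_p=(p-1)/(2p^2)$. For $\cF\cap(-\cF)$ the excluded density is doubled when $p\equiv3\bmod4$. The large sieve \cite{Hux} gives the bound
$$
\ll\prod_{i=1}^3(B_i+y^2)\cdot\bigg(\sum_{\substack{d\leq y\\ d\text{ odd, squarefree}}}\prod_{p\mid d}\frac{\omega_p}{1-\omega_p}\bigg)^{-1}
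$$
for any $y\geq1$. The sum is $\gg(\log y)^{1/2}$ in case (1), and $\gg(\log y)^{3/4}$ in case (3). We take $y^2=\min B_i$. For (2), write $Q=Q_0+rQ'$ and sieve $Q'$ by the primes not dividing $2r$. This loses at most a factor $r/\varphi(r)$ in the sum.
\end{proof}

A resultant $\pm1$ forces $Q$ to be primitive, and only $O(B^{5/2})$ forms of height at most $B$ have square discriminant. For the other primitive forms we use Landesman's theorem \cite[Thm.~2.1]{Land}. It says that the class of $Q$ in the Picard group of its order is killed by $n$ if and only if some integral binary form of degree $n$ has resultant $\pm1$ with $Q$. We may take $n\geq3$, and then make the leading coefficient non-zero by adding a multiple of $x^{n-2}Q$.

The class of $Q$ has odd order in the Picard group if and only if $Q\in\cF$ or $-Q\in\cF$. This is clear for $D<0$. For $D>0$, the Picard group is the quotient of $C(D)$ by a class of order at most $2$, which carries $(a,b,c)$ to $(-a,b,-c)$, and the latter is inverse to $-Q$. Lemma~\ref{l:sieve}(3) now yields
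\begin{equation}\label{eq:NF}
N(B)=2\,\#\big(\cF\cap[-B,B]^3\big)+O\big(B^3/(\log B)^{3/4}\big).
\end{equation}

Consider the measures
$$
\nu_B=\frac{\sqrt{\log B}}{B^3}\sum_{Q\in\cF}\delta_{Q/B}
$$
on $\RR^3$. By Lemma~\ref{l:sieve}(1), every sequence $B\to\infty$ has a subsequence along which $\nu_B$ converges vaguely, and the limit is $\rho(Q)\,dQ$ for a bounded function $\rho$. This function is $\mathrm{SL}_2(\ZZ)$-invariant and vanishes on negative definite forms. We fix such a subsequence and determine $\rho$.

Let $\cR$ be the standard fundamental domain in the upper half plane, with one point from each orbit, and let $d\mathrm A$ be hyperbolic area. For positive definite $Q$, let $z_Q$ be the root of $Q(z,1)$ in the upper half plane, and put $\ell(Q)=\mathbf 1_{z_Q\in\cR}$. For indefinite $Q$, let $\ell(Q)$ be the length of the part in $\cR$ of the geodesic joining the roots. Put $\ell(Q)=0$ for all other forms. Define $\ell_y(Q)$ in the same way, using only the part of $\cR$ above height $y$.

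\begin{lemma}\label{l:cusp}
For $y\geq2$ and $B\geq y^2$, we have
$$
\sum_{\substack{Q\in\cF\\|\disc Q|\leq B^2}}\ell_y(Q)\ll\frac{\log y}{y}\cdot\frac{B^3}{\sqrt{\log B}}.
$$
\end{lemma}

\begin{proof}
Only forms with $0<|a|\leq B/(2y)$ contribute. Group them into orbits under $z\mapsto z+1$. Each orbit has a representative with $|b|\leq|a|$, and then $|c|\ll B^2/|a|$. A definite orbit contributes at most $1$. An indefinite orbit contributes the length of its geodesic above height $y$, which is $O(\log(B/|a|))$. By Lemma~\ref{l:sieve}(1), the range $a_0\leq|a|<2a_0$ contributes $O(a_0B^2\log(B/a_0)/\sqrt{\log2a_0})$. It remains to sum over powers of two $a_0\leq B/(2y)$.
\end{proof}

The function $\ell-\ell_y$ is bounded and continuous almost everywhere, and it has bounded support on $|\disc Q|\leq t$. By Lemma~\ref{l:cusp}, we may therefore pass to the limit in integrals of $\ell$ against $\nu_B$ over such regions.

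Let $\eta_D>1$ be the least unit of norm $1$ when $D>0$. The sum of $\ell$ over a class of forms is $1$ if $D<0$, and it is $2\log\eta_D$ if $D>0$. By the class number formula,
\begin{equation}\label{eq:cnf}
\sum_{\substack{Q\in\cF\\ \disc Q=D}}\ell(Q)=\frac{\sqrt{|D|}\,L(1,\chi_D)}{h_{2^\infty}(D)}\times
\begin{cases}1/\pi&\text{if }D<-4,\\ 2&\text{if }D>0.\end{cases}
\end{equation}
Lemma~\ref{l:mean} and partial summation then give, for every $t>0$,
\begin{equation}\label{eq:mass}
\int_{0<-\disc Q\leq t}\ell\rho\,dQ=\frac{\sqrt2}{3\pi}\gamma_-t^{3/2},\qquad
\int_{0<\disc Q\leq t}\ell\rho\,dQ=\frac{2\sqrt2}{3}\gamma_+t^{3/2}.
\end{equation}

\subsection{Positive discriminant}

\begin{lemma}\label{l:pos}
We have $\rho=6\sqrt2\,\gamma_+/\pi^2$ almost everywhere on the indefinite forms.
\end{lemma}

\begin{proof}
The real forms of a given positive discriminant make up the quotient of $\mathrm{SL}_2(\RR)$ by its diagonal subgroup. The group $\mathrm{SL}_2(\ZZ)$ acts ergodically on this quotient, because the geodesic flow on the modular surface is ergodic. Hence $\rho$ is almost everywhere a function of the discriminant.

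Write $a+c=r\sinh s$ and $(a-c,b)=r\cosh s\,(\cos\vartheta,\sin\vartheta)$. Then $\disc Q=r^2$ and $dQ=\frac12r^2\cosh s\,dr\,ds\,d\vartheta$. Crofton's formula for oriented geodesics gives $\int\ell\cosh s\,ds\,d\vartheta=2\pi\mathrm A(\cR)=2\pi^2/3$. Thus $\int_{0<\disc Q\leq t}\ell\,dQ=\pi^2t^{3/2}/9$. Comparing this with \eqref{eq:mass} for all $t$ proves the lemma.
\end{proof}

\subsection{Negative discriminant}

Here the action of ideals of small norm takes the place of the geodesic flow.

\begin{lemma}\label{l:neg}
We have $\rho=6\sqrt2\,\gamma_-/\pi^2$ almost everywhere on the positive definite forms.
\end{lemma}

\begin{proof}
Let $w$ be a continuous function on the modular surface with mean zero and $|w|\leq1$. For $D<0$, let $\mathcal W(D)$ be the sum of $w(z_Q)$ over the $Q\in\cF$ of discriminant $D$ with $z_Q\in\cR$. We claim that
\begin{equation}\label{eq:weyl}
\sum_{0<-D\leq B^2}|\mathcal W(D)|=o\big(B^3/\sqrt{\log B}\big).
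\end{equation}

Fix $k\geq1$. If $2^k$ does not kill the Sylow $2$-subgroup of $C(D)$, then $|G(D)|\geq2^k$. By \eqref{eq:tail} and \eqref{eq:cnf}, such $D$ contribute $O(2^{-k}B^3/\sqrt{\log B})$. We consider only the other $D$, and put $e=2^k$.

Let $p$ be an odd prime. Each $l\in\mathbb P^1(\ZZ/p^e\ZZ)$ defines a sublattice of $\ZZ^2$ of index $p^e$. Restricting the positive definite form with root $z$ to this sublattice gives a point $z_l$ of the modular surface. For a form $Q$ modulo $p^e$, put
$$
\Theta_p(z,Q)=\begin{cases}-w(z)+\sum_{l:\,Q(l)=0}w(z_l)&\text{if }(\frac{\disc Q}{p})=1,\\ w(z)&\text{otherwise.}\end{cases}
$$
In the first case $Q$ has exactly two zeros $l$, so $|\Theta_p|\leq3$.

Suppose that $(\frac Dp)=1$ and that $Q$ corresponds to an ideal $\mathfrak a$. The two sublattices are then $\mathfrak a\mathfrak p^e$ and $\mathfrak a\overline{\mathfrak p}^e$, where $(p)=\mathfrak p\overline{\mathfrak p}$. The class of $\mathfrak p^e$ has odd order, so multiplication by it permutes the classes of odd order. Hence, whatever the value of $(\frac Dp)$, the sum $\mathcal W(D)$ is unchanged if $w(z_Q)$ is replaced by $\Theta_p(z_Q,Q)$.

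Now fix $z$ and let $Q$ be uniformly random modulo $p^e$. The first case has probability $\frac12(1-p^{-2})$, and by symmetry every $l$ is equally likely to be a zero. So $\Theta_p$ has mean $T_pw(z)+O(p^{-2})$, where $T_pw(z)$ is the average of $w(z_l)$ over all $l$. By the equidistribution of Hecke points \cite{COU}, we have $\|T_pw\|_2\to0$ as $p\to\infty$.

Choose $J$ odd primes $p>J$ with $\|T_pw\|_2\leq J^{-1/2}$. Let $\Theta$ be the average of the corresponding $\Theta_p$, and let $r=\prod p^e$, so that $r/\varphi(r)\ll1$. For fixed $z$, the $\Theta_p$ are independent functions of $Q$ modulo $r$. Computing the second moment gives
$$
\int_\cR\frac1{r^3}\sum_{Q\bmod r}|\Theta(z,Q)|\,d\mathrm A(z)\ll J^{-1/2}.
$$
By Lemma~\ref{l:sieve}(2), any vague limit of the part of $\nu_B$ coming from one class modulo $r$ has density $O(r^{-3})$. On positive definite forms we have $dQ=\frac14\sqrt t\,dt\,d\mathrm A(z_Q)$, with $t=-\disc Q$. Since $\Theta$ is bounded and is continuous in $z$, Lemma~\ref{l:cusp} now yields
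$$
\limsup_{B\to\infty}\frac{\sqrt{\log B}}{B^3}\sum_{\substack{Q\in\cF,\ z_Q\in\cR\\0<-\disc Q\leq B^2}}|\Theta(z_Q,Q)|\ll J^{-1/2}.
$$
Letting $J\to\infty$ and then $k\to\infty$, we obtain \eqref{eq:weyl}.

It follows that $\int_{0<-\disc Q\leq t}w(z_Q)\ell\rho\,dQ=0$ for all $t$ and all $w$ as above. Hence $\rho$ is almost everywhere a function of the discriminant on the positive definite forms. Since $\int_{0<-\disc Q\leq t}\ell\,dQ=\pi t^{3/2}/18$, the lemma follows from \eqref{eq:mass}.
\end{proof}

We can now complete the proof of Theorem~\ref{t:1}. By Lemmas~\ref{l:pos} and~\ref{l:neg}, the limit of $\nu_B$ does not depend on the subsequence. An elementary integration shows that the indefinite forms in $[-1,1]^3$ have volume $(41+6\log2)/9$. The positive definite forms in this cube therefore have volume $(31-6\log2)/18$. By \eqref{eq:NF},
$$
\lim_{B\to\infty}\frac{N(B)\sqrt{\log B}}{B^3}=\frac{12\sqrt2}{\pi^2}\Big(\frac{31-6\log2}{18}\,\gamma_-+\frac{41+6\log2}{9}\,\gamma_+\Big).
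$$
Inserting the values of $\gamma_\pm$ from Lemma~\ref{l:mean} gives the constant in Theorem~\ref{t:1}.

\end{document}
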